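\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Weak existence for degenerate McKean-Vlasov equations\\ without continuity in the degenerate variables}
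\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct weak solutions of degenerate McKean-Vlasov equations whose coefficients may be merely measurable in all space variables. The noise acts through smooth vector fields that generate a locally finitely generated Lie algebra. This covers H\"ormander's condition, and also analytic fields with no rank condition. The main tool is a Krylov estimate for general H\"ormander systems with drift. An example shows that smoothness of the fields alone does not give existence.
\end{abstract}

\section{Introduction}\label{intro}
This paper concerns the McKean-Vlasov (MKV) equation
\begin{equation}\label{mkv}
 dX_t=B(t,X_t,\mu_{X_t})dt+\Sigma(t,X_t,\mu_{X_t})dW_t,\qquad t\in[0,T],
\end{equation}
in $\R^N$, when $\Sigma\Sigma^*$ is singular and the coefficients are discontinuous. Here $W$ is a Brownian motion of any finite dimension and $\mu_{X_t}$ is the distribution of $X_t$. The example to keep in mind is
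\begin{equation}\label{model}
 \begin{cases}
 dX_{0,t}=F(t,X_t)dt,\\
 dX_{1,t}=B_1(t,X_t,\mu_{X_t})dt+\Sigma_1(t,X_t,\mu_{X_t})dW_t,
 \end{cases}
\end{equation}
with $\Sigma_1\Sigma_1^*$ positive definite. The choice $F(t,x)=x_1$ gives the Langevin equation.

Weak existence for \eqref{mkv} is classical for continuous coefficients \cite{Fun}. For non-degenerate noise, Krylov's estimate \cite{Kry} allows measurable coefficients \cite{MV}. Veretennikov \cite{Ver} and then Pascucci, Rondelli and Veretennikov \cite{PRV} combined the two situations. In \cite{PRV} all coefficients, including $F$, are integrals of kernels against the law. The kernels are measurable in the non-degenerate variables and {\it continuous in the degenerate ones}. The initial law has a finite fourth moment, or a moment of order $2+\e$ according to a remark there. For the Langevin equation, Zhang \cite{Zha} treats measurable diffusion coefficients that do not depend on the velocity.

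The obstacle to removing continuity was the lack of a Krylov estimate for the whole process. For $F(t,x)=x_1$ this estimate was obtained in 2026. It appears in Hao and Zhang \cite{HZ}, who deduce weak existence for the Langevin equation with bounded measurable coefficients independent of the law. It also appears in the note \cite{LMMNSZ}, which explains a proof found by GPT-6 Astra. Sharp exponents for special classes of coefficients are given in \cite{LMM}. The proofs in \cite{HZ,LMMNSZ} rest on a Gaussian smoothing whose commutator with the linear transport is explicit. We prove the estimate for every H\"ormander system, and then an existence theorem that does not even require hypoellipticity.

\medskip
We now describe the setting.

\begin{notation}
We write $x=(y,z)\in\R^k\times\R^n$ and $X_t=(Y_t,Z_t)$, where $k\ge0$, $n\ge1$ and $k+n=N$. Continuity will be required only in $y$, which is absent if $k=0$. The set $\mathcal P_1$ consists of the laws on $\R^N$ with $\|\mu\|_1:=\int|x|\mu(dx)<\infty$, and carries the $1$-Wasserstein distance.
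\end{notation}

\begin{assumption}[\bf Structure]\label{H1}
Equation \eqref{mkv} is the It\^o form of the system
\begin{equation}\label{sys}
 \begin{cases}
 dY_t=B_0(t,X_t,\mu_{X_t})dt+\Sigma_0(t,X_t,\mu_{X_t})dW_t,\\
 dZ_t=V_0(t,Z_t)dt+\sum_{i=1}^dV_i(t,Z_t)\circ dM^i_t,
 \end{cases}
\end{equation}
where $d\ge1$, $\circ$ is the Stratonovich differential and
$$dM_t=B_1(t,X_t,\mu_{X_t})dt+\Sigma_1(t,X_t,\mu_{X_t})dW_t.$$
Explicitly, with $V=(V_1,\dots,V_d)$,
$$B=\begin{pmatrix}B_0\\ V_0+VB_1+\frac12\sum_{i,j}(\Sigma_1\Sigma_1^*)^{ij}(V_i\cdot\nabla_z)V_j\end{pmatrix},
\qquad \Sigma=\begin{pmatrix}\Sigma_0\\ V\Sigma_1\end{pmatrix}.$$
The functions $V_i$ are smooth on $J\times\R^n$ for an open interval $J\supset[0,T]$. Put
$$D_0=\partial_t+V_0\cdot\nabla_z,\qquad D_i=V_i\cdot\nabla_z,\quad 1\le i\le d,$$
and call {\it commutators} these fields and their iterated Lie brackets. Every point of $J\times\R^n$ has a neighborhood on which all commutators are linear combinations, with smooth coefficients, of finitely many of them.
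\end{assumption}

The last condition holds in each of the following cases.
\begin{itemize}
\item The commutators span $\R^{1+n}$ at every point (H\"ormander's condition), or more generally a space of constant dimension. One then chooses a local frame among them.
\item The $V_i$ are real analytic. The ring of analytic germs is Noetherian, so near a given point, for some $s$, the commutators of length $s+1$ are combinations of shorter ones. Induction on the length handles all the others on the same neighborhood.
\end{itemize}

\begin{assumption}[\bf Growth and ellipticity]\label{H2}
The functions $B_0,B_1,\Sigma_0,\Sigma_1$ are Borel on $[0,T]\times\R^N\times\mathcal P_1$, and for some $\mathbf c>0$
$$|B(t,x,\mu)|+|\Sigma(t,x,\mu)|\le\mathbf c(1+|x|+\|\mu\|_1).$$
For each $R$ there is $\lambda_R>0$ such that $|B_1|+|\Sigma_1|\le\lambda_R^{-1}$ and $\Sigma_1\Sigma_1^*\ge\lambda_RI$ whenever $|x|+\|\mu\|_1\le R$.
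\end{assumption}

Let $\mathcal C$ be the class of Borel functions $f(y,z)$ of at most linear growth that are continuous in $y$ for each $z$. We write $\mu_j\Rightarrow\mu$ if $\int f\,d\mu_j\to\int f\,d\mu$ for all $f\in\mathcal C$. This is a variant of the stable convergence of \cite{JM}. It is stronger than Wasserstein convergence, so the next assumption is weaker than Wasserstein continuity.

\begin{assumption}[\bf Partial continuity]\label{H3}
Let $\Phi$ be any of $B_0,B_1,\Sigma_0,\Sigma_1$. For every $(t,z)$, if $y_j\to y$ and $\mu_j\Rightarrow\mu$, then $\Phi(t,y_j,z,\mu_j)\to\Phi(t,y,z,\mu)$.
\end{assumption}

\begin{remark}\label{kernel}
Assumption \ref{H3} holds for $\Phi(t,x,\mu)=\int f(t,x,x')\mu(dx')$ when $f$ is Borel, has linear growth in $(x,x')$, and is continuous in $(y,y')$ for fixed $(t,z,z')$. Indeed, both $f(t,y,z,\cdot)$ and
$$\omega_\delta(\cdot)=\sup_{|\bar y-y|\le\delta}|f(t,\bar y,z,\cdot)-f(t,y,z,\cdot)|$$
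belong to $\mathcal C$. Hence $\limsup_j|\Phi(t,y_j,z,\mu_j)-\Phi(t,y,z,\mu)|\le\int\omega_\delta\,d\mu$, which tends to $0$ with $\delta$. If $k=0$, every Borel kernel of linear growth is allowed. The assumption is also preserved if $\Phi$ is replaced by $g(t,y,z,\Phi)$, with $g$ Borel and continuous in its second and last arguments.
\end{remark}

\begin{definition}[\bf Weak solution]
A weak solution of \eqref{mkv} consists of a filtered probability space, a Brownian motion $W$ on it, and a continuous adapted process $X$ with $\EE[\sup_{t\le T}|X_t|]<\infty$ that satisfies the integral form of \eqref{mkv} almost surely.
\end{definition}

The main result is the following.

\begin{theorem}[\bf Existence]\label{t1}
Under Assumptions \ref{H1}, \ref{H2} and \ref{H3}, equation \eqref{mkv} has a weak solution for every initial law $\mu_0\in\mathcal P_1$. For every $p\ge1$ this solution satisfies
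\begin{equation}\label{moments}
 \EE\Big[\sup_{t\le T}|X_t|^p\Big]\le C\big(1+\EE[|X_0|^p]\big),\qquad
 \EE\big[|X_t-X_s|^p\big]\le C\big(1+\EE[|X_0|^p]\big)|t-s|^{p/2},
\end{equation}
with $C$ depending only on $p,\mathbf c,T,N$.
\end{theorem}

Three special cases show how this compares with earlier work.
\begin{itemize}
\item Take $y=x_0$, $z=x_1$, $V_0=0$, $V=I$ and $\Sigma_0=0$. By Remark \ref{kernel} we recover the existence theorem of \cite{PRV}; if there is no noise, add a dummy Brownian component $z$. We need only a first moment and no uniformity in the continuity assumption. Nonlinear dependence on the law, suggested in a remark of \cite{PRV}, is allowed.
\item Take $k=0$, $z=(x_0,x_1)$, $V_0=(F,0)$ and $(D_1,\dots,D_d)=\nabla_{x_1}$. Then \eqref{model} is solvable with {\it no continuity in any space variable} of $B_1,\Sigma_1$ or their kernels. It suffices that $F$ has linear growth and is either analytic, or smooth with H\"ormander's condition. The existence result of \cite{HZ} is the case $F=x_1$ with bounded coefficients independent of the law. Further cases are the relativistic drift $x_1/\sqrt{1+|x_1|^2}$, chains of any length, and all linear $F$, with or without Kalman's rank condition.
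\item Non-constant fields $V_i$, with bounded $B_1,\Sigma_1$, give diffusions with measurable coefficients on the Heisenberg group. They also give the Asian option model $dS_t=\sigma S_tdW_t$, $dA_t=S_tdt$, with $\sigma$ bounded, bounded away from zero and measurable in $(t,S,A)$.
\end{itemize}

The analytic input is our second result. In it, $S$ is a smooth manifold with a smooth positive volume density, and repeated indices are summed from $1$ to $d$.

\begin{theorem}[\bf Krylov estimate]\label{t2}
Let $D_0,\dots,D_d$ be smooth vector fields on $S$ whose commutators span every tangent space. Let $K\subset S$ be compact and $\lambda\in(0,1)$. There are finite constants $q>1$ and $C$, depending only on these data, with the following property.

Let $\tau$ be a bounded stopping time and $(\xi_t)_{t\le\tau}$ a continuous adapted process with values in $K$. Let $a_t=a_t^*$ and $\beta_t$ be progressively measurable, with $\lambda I\le a_t\le\lambda^{-1}I$ and $|\beta_t|\le\lambda^{-1}$ for $t\le\tau$. Suppose that
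$$\varphi(\xi_{t\wedge\tau})-\int_0^{t\wedge\tau}\big(a^{ij}_sD_iD_j\varphi+\beta^i_sD_i\varphi+D_0\varphi\big)(\xi_s)ds$$
is a martingale for every $\varphi\in C_c^\infty(S)$. Then, for every Borel $f\ge0$,
\begin{equation}\label{krylov}
 \EE\Big[\int_0^\tau f(\xi_t)dt\Big]\le C\big(1+\EE[\tau]\big)\|f\|_{L^q(K)}.
\end{equation}
\end{theorem}

There is no restriction on the ellipticity ratio. Inequality \eqref{krylov} is the probabilistic form of an Aleksandrov estimate. The note \cite{LMMNSZ} names the lack of such an estimate as a long-standing obstacle for both Kolmogorov equations and Carnot groups, and treats the kinetic case. We know of no earlier proof for general H\"ormander systems or for the Heisenberg group. (That note also refers to supplementary material on estimates of this type, which we have not consulted.)

From \cite{HZ,LMMNSZ} we take the overall plan: follow the $L^p$ norm of the smoothed occupation measure across scales, average the coefficient against that measure, and absorb the error through a factor $p-1$. In our setting the smoothed measure solves no usable equation. We replace the energy identities of those papers by a Campanato-type decay estimate and a square function bound valid for arbitrary measures. Freezing a coefficient against a singular measure is an idea of \cite{DR}, and controlling a measure by a Carleson condition on the coefficients is in the spirit of \cite{FKP}.

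Since analytic drifts need no rank condition, one may ask whether smoothness alone is enough. It is not, even without dependence on the law.

\begin{theorem}[\bf Non-existence]\label{t3}
There are $F\in C^\infty(\R^2)$, bounded together with each of its derivatives, and a Borel function $\sigma:\R^3\to\{1,2\}$ such that the planar system
\begin{equation}\label{counter}
 dX_{0,t}=F(t,X_{1,t})dt,\qquad dX_{1,t}=\sigma(t,X_{0,t},X_{1,t})dW_t,\qquad X_{0,0}=X_{1,0}=0,
\end{equation}
has no weak solution on $[0,T]$, for any $T>0$.
\end{theorem}

Thus finite generation cannot be deleted from Assumption \ref{H1}, nor can continuity in $y$ be deleted from Assumption \ref{H3}. We do not address uniqueness or the best exponent $q$.

\medskip
Sections \ref{s2}, \ref{s3} and \ref{s4} prove Theorems \ref{t1}, \ref{t2} and \ref{t3}, in this order. Section \ref{s2} uses Theorem \ref{t2}; apart from this the three sections are independent, and auxiliary notation is local to each. The letters $C$ and $c$ stand for positive constants whose values may change.

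\section{Existence: proof of Theorem \ref{t1}}\label{s2}
We apply a set-valued fixed point theorem on a compact set of laws, as is common for mean field games \cite{Lac}. The occupation measures may be singular with respect to Lebesgue measure. The main point is that a single finite measure nevertheless controls all of them.

\subsection{Step 1: a compact set of laws}
Let $m\ge0$ be a continuous function on $[0,T]$. Consider an It\^o process $X$ for which the norms of the drift and diffusion coefficients add up to at most $2\mathbf c(1+|X_t|+m(t))$. The Burkholder-Davis-Gundy and Gr\"onwall inequalities, applied conditionally on $X_0$, give
$$\EE\Big[\sup_{s\le t}|X_s|^2\,\Big|\,X_0\Big]\le C\Big(1+|X_0|^2+\int_0^tm(s)^2ds\Big).$$
If $X_0$ has law $\mu_0$, we take square roots and then expectations, and obtain
$$\EE[|X_t|]^2\le C_0\Big(1+\|\mu_0\|_1^2+\int_0^tm(s)^2ds\Big),\qquad C_0=C_0(\mathbf c,T,N).$$
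From now on $m(t)^2:=C_0(1+\|\mu_0\|_1^2)e^{C_0t}$, so that the last inequality reads
\begin{equation}\label{first}
 \EE[|X_t|]\le m(t).
\end{equation}
For any initial law, any $p\ge1$ and $s\ne t$, the same conditional argument gives
\begin{equation}\label{cond}
 \EE\Big[\sup_{r\le T}|X_r|^p+\frac{|X_t-X_s|^p}{|t-s|^{p/2}}\,\Big|\,X_0\Big]\le C\big(1+|X_0|+\|\mu_0\|_1\big)^p .
\end{equation}

Let $\mathbb A$ be the closed convex set of pairs $\vt=(b,a)$, where $b\in\R^{k+d}$ and $a$ is a nonnegative symmetric matrix of order $k+d$. Denote by $a'$ the lower right $d\times d$ block of $a$. With $(\mathsf D_1,\dots,\mathsf D_{k+d})=(\partial_{y_1},\dots,\partial_{y_k},D_1,\dots,D_d)$, set
$$\cA_\vt=D_0+\sum_ib^i\mathsf D_i+\sum_{i,j}a^{ij}\mathsf D_i\mathsf D_j
 =\partial_t+\bar b(t,z,\vt)\cdot\nabla_x+\operatorname{tr}\big(\bar a(t,z,\vt)\nabla_x^2\big).$$
The functions $\bar b,\bar a$ are continuous, and affine in $\vt$. Our equation corresponds to
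$$\vt^\circ(t,x,\mu)=\bigg(\binom{B_0}{B_1},\ \frac12\binom{\Sigma_0}{\Sigma_1}\binom{\Sigma_0}{\Sigma_1}^{\!*}\,\bigg)(t,x,\mu),$$
for which $\bar b=B$ and $2\bar a=\Sigma\Sigma^*$. Let $\Gamma(t,x)$ be the set of $\vt\in\mathbb A$ such that
$$|\bar b|^2+2\operatorname{tr}\bar a<2\mathbf c^2(1+|x|+m(t))^2,\qquad |\vt|<\Lambda(x),\qquad a'>\Lambda(x)^{-1}I.$$
By Assumption \ref{H2} we can fix a continuous function $\Lambda>0$ such that $\vt^\circ(t,x,\mu)\in\Gamma(t,x)$ whenever $\|\mu\|_1\le m(t)$. Each $\Gamma(t,x)$ is convex, and the graph of $\Gamma$ is relatively open in $[0,T]\times\R^N\times\mathbb A$.

A {\it control} is a Borel function $\vt$ with $\vt(t,x)\in\Gamma(t,x)$ everywhere. It is {\it regular} if it is continuous in $y$. Let $\cS(\vt,\mu)$ be the set of laws on $C([0,T];\R^N)$, with initial law $\mu$, under which
$$\varphi(t,X_t)-\int_0^t\cA_\vt\varphi(s,X_s)ds$$
is a martingale for all $\varphi\in C_c^\infty(\R^{1+N})$. We abbreviate $\cS(\vt)=\cS(\vt,\mu_0)$. By the equivalence between martingale problems and weak solutions \cite{SV}, these are the laws of the weak solutions of \eqref{sys} with $b$ and $(2a)^{1/2}$ in place of $\binom{B_0}{B_1}$ and $\binom{\Sigma_0}{\Sigma_1}$.

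Let $\cK_0$ be the union of the sets $\cS(\vt)$ over all controls, and let $\cK$ be its weakly closed convex hull. By \eqref{cond} with $p=4$ and Kolmogorov's criterion, applied on the events $\{|X_0|\le R\}$, the set $\cK$ is compact. By \eqref{cond} with $p=1,2$, the variable $X^*=\sup_t|X_t|$ satisfies
\begin{equation}\label{ui}
 \EE^P[X^*\one_{X^*>L}]\le C\int\min\{1+|x|,\ L^{-1}(1+|x|)^2\}\mu_0(dx)\xrightarrow[L\to\infty]{}0
\end{equation}
for $P\in\cK_0$, where $C$ now depends on $\|\mu_0\|_1$. By lower semicontinuity, \eqref{first} and \eqref{ui} hold for all $P\in\cK$.

\subsection{Step 2: confinement to an orbit}
Let $\mathfrak g$ be the real Lie algebra generated by $D_0,\dots,D_d$. The {\it orbit} of a point of $J\times\R^n$ is the set of points reached from it by following finitely many integral curves of elements of $\mathfrak g$. We use the orbit theorem of Hermann, Nagano and Sussmann (see \cite{Sus} and \cite[Chap.~5]{AS}) in this form. Each orbit $S$ is a connected immersed submanifold, and the integral curves just mentioned are smooth curves in $S$. Under the finite generation condition of Assumption \ref{H1}, the commutators span exactly the tangent space of $S$ at each of its points.

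Theorem \ref{t2} therefore applies on $S$. Some care is needed because $S$ may be neither closed nor embedded. For a law $P$ and a Borel set $A\subset[0,T]\times\R^n$, put
$$\rho_P(A)=\EE^P\Big[\int_0^T\one_A(t,Z_t)dt\Big].$$

\begin{lemma}\label{orbit}
Fix $x=(y,z)$, and let $A_j$ be Borel sets decreasing to $\emptyset$. Then $\rho_P(A_j)\to0$, uniformly over all controls $\vt$ and all $P\in\cS(\vt,\delta_x)$.
\end{lemma}

\begin{proof}
Fix $\e\in(0,1)$. All sets and constants chosen below are independent of $\vt$ and $P$. Realize $P$ by a weak solution of \eqref{sys} and put $\xi_t=(t,Z_t)$. Let $S$ be the orbit of $(0,z)$, with the induced Riemannian volume, and let $\ell=\dim S$. By \eqref{cond} there is a compact set of paths $\mathcal H$ with $\PP(X\in\mathcal H)\ge1-\e/2$. Choose $R$ so that these paths stay in the open ball of radius $R$, and set $\mathcal Q=[0,T]\times\{|z|\le R\}$.

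\smallskip\noindent{\it The rank does not degenerate.}
By a partition of unity, there are commutators $H_1,\dots,H_\kappa$ such that near $\mathcal Q$ every commutator is a smooth combination of them. Let $H$ be the matrix with these columns. Let $\omega$ be the vector of its $\ell\times\ell$ minors, and $\Delta=|\omega|^2$. Then $\Delta(\xi_0)>0$.

We differentiate the minors as in \cite{NSW}. If $\mathsf J_i$ is the Jacobian matrix of $D_i$, the derivative of the column $H_\alpha$ along $D_i$ is $\mathsf J_iH_\alpha+[D_i,H_\alpha]$. Hence $D_iH=\mathsf J_iH+H\mathsf C_i$ with smooth matrices $\mathsf C_i$. The Cauchy-Binet formula gives $D_i\omega=\mathsf N_i\omega$ with smooth matrices $\mathsf N_i$. It follows that $D_i\log\Delta$ and $D_iD_j\log\Delta$ are bounded on $\mathcal Q\cap\{\Delta>0\}$, for $0\le i,j\le d$.

Let $0<\delta<\Delta(\xi_0)$, and stop the process when $|X|$ reaches $R$ or $\Delta(\xi)$ reaches $\delta$. By It\^o's formula and Doob's inequality, the supremum of $|\log\Delta(\xi_t)-\log\Delta(\xi_0)|$ up to that time has expectation bounded independently of $\delta$. So we can fix $\delta$ such that the event
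$$\mathcal G=\{X\in\mathcal H\}\cap\{\xi_t\in\mathcal Q_\delta\text{ for all }t\le T\},\qquad \mathcal Q_\delta:=\mathcal Q\cap\{\Delta\ge\delta\},$$
has probability at least $1-\e$.

\smallskip\noindent{\it A compact subset of the orbit.}
At each $\zeta\in S\cap\mathcal Q_\delta$ there are $\ell$ columns $H_{\alpha_1},\dots,H_{\alpha_\ell}$ whose exterior product has norm bounded below by a fixed constant. Put
$$e_\zeta(s)=\exp\Big(\sum_js_jH_{\alpha_j}\Big)\zeta,\qquad s\in\R^\ell,\ |s|\le\eta.$$
For small $\eta$ these maps take values in $S$ and have uniformly bounded second derivatives. Hence there are $\eta,c>0$, independent of $\zeta$, such that $e_\zeta$ is an immersion and $|e_\zeta(s)-\zeta|\ge c|s|$. The set $e_\zeta(\{|s|<\eta\})$ is open in $S$, and its boundary in $S$ is contained in $e_\zeta(\{|s|=\eta\})$. Consequently, a path that is continuous in $S$, starts at $\zeta$, and stays at Euclidean distance less than $c\eta$ from $\zeta$ cannot leave this set.

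By equicontinuity, choose $j_0$ such that, when $X\in\mathcal H$, the path $\xi$ oscillates by less than $c\eta$ on intervals of length $T/j_0$. We may assume $\eta$ was taken so small that all the flows below are defined. Set $K_0=\{(0,z)\}$ and
$$K_{j+1}=\Big\{\exp\Big(\sum_\alpha s_\alpha H_\alpha\Big)\zeta:\ \zeta\in K_j\cap\mathcal Q_\delta,\ s\in\R^\kappa,\ |s|\le\eta\Big\}.$$
By induction these sets are compact in $S$. Let $K$ be a compact neighborhood in $S$ of $K_0\cup\dots\cup K_{j_0}$.

\smallskip\noindent{\it Conclusion.}
The equation $d\xi'=D_0(\xi')dt+\sum_iD_i(\xi')\circ dM^i$, $\xi'_0=(0,z)$, has a solution on the manifold $S$, defined until it leaves every compact subset of $S$ \cite[Sect.~1.2]{Hsu}. By pathwise uniqueness in $J\times\R^n$, it equals $\xi$ as long as it is defined. Let $\tau$ be the minimum of $T$, the first time $|X|\ge R$, and the exit time of $\xi'$ from the interior of $K$.

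On $\mathcal G$, the previous paragraphs, applied on successive intervals of length $T/j_0$, show that $\xi'_t\in K_0\cup\dots\cup K_{j_0}$ for $t\le\tau$. Thus $\tau=T$ on $\mathcal G$. Theorem \ref{t2}, applied to $\xi'$, yields
$$\rho_P(A_j)\le\e T+\EE\Big[\int_0^\tau\one_{A_j}(\xi'_t)dt\Big]\le\e T+C\operatorname{vol}_S(A_j\cap K)^{1/q}.$$
Let $j\to\infty$ and then $\e\to0$.
\end{proof}

\subsection{Step 3: a reference measure}
\begin{proposition}\label{ref}
There is a finite measure $\pi(dt,dz)=\pi_t(dz)dt$ on $[0,T]\times\R^n$ such that
\begin{equation}\label{uac}
 \lim_{\delta\to0}\ \sup\{\rho_P(A):\ P\in\cK,\ \pi(A)<\delta\}=0.
\end{equation}
\end{proposition}

\begin{proof}
Let $A_j\downarrow\emptyset$ and $P_j\in\cS(\vt_j)$ for arbitrary controls $\vt_j$. For $\mu_0$-almost every $x$, the conditional law $P_j^x$ given $X_0=x$ belongs to $\cS(\vt_j,\delta_x)$ for all $j$. Lemma \ref{orbit} and dominated convergence give
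$$\rho_{P_j}(A_j)=\int\rho_{P_j^x}(A_j)\mu_0(dx)\to0.$$
So the bounded family $\{\rho_P:P\in\cK_0\}$ is uniformly countably additive. By the Bartle-Dunford-Schwartz theorem \cite[IV.9.1--2]{DS}, such a family is uniformly absolutely continuous with respect to some finite measure $\pi$.

No $\rho_P$ charges a set $\mathcal N\times\R^n$ with $\mathcal N$ Lebesgue-null. After removing one such set from $\pi$, we may assume that its time marginal is absolutely continuous, and we disintegrate it. Finally, the implication $\pi(A)<\delta\Longrightarrow\rho_P(A)\le\e$ is preserved by convex combinations. For open $A$ it is also preserved by weak limits. Outer regularity of $\pi$ extends it to Borel sets.
\end{proof}

The densities $\varrho_P=d\rho_P/d\pi$, $P\in\cK$, are therefore uniformly integrable. By de la Vall\'ee Poussin's criterion there is a function $\Psi\ge0$, with $\Psi(r)/r\to\infty$ as $r\to\infty$, such that
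\begin{equation}\label{dlvp}
 \sup_{P\in\cK}\int\Psi(\varrho_P)d\pi<\infty.
\end{equation}
For almost every $t$, the law of $Z_t$ under $P$ is $\varrho_P(t,\cdot)\pi_t$.

\subsection{Step 4: the equation with a frozen law}
We use the Scorza-Dragoni form of Lusin's theorem. Given a finite Borel measure in the variable $w$, a Borel function of $(w,y)$ that is continuous in $y$ is jointly continuous on $\{w\in A\}$, for a compact set $A$ whose complement has arbitrarily small measure.

\begin{lemma}\label{lusin}
For every regular control $\vt$ and every $\delta>0$ there are a continuous control $\vt^*$ and a compact set $A$ such that $\pi(A^c)<\delta$ and $\vt^*(t,y,z)=\vt(t,y,z)$ whenever $(t,z)\in A$.
\end{lemma}

\begin{proof}
Choose $A$ so that $\vt$ is continuous on the closed set $A'=\{(t,y,z):(t,z)\in A\}$. By Tietze's theorem, followed by projection onto $\mathbb A$, extend $\vt|_{A'}$ to a continuous $\mathbb A$-valued function $\tilde\vt$. The set $O$ where $\tilde\vt\in\Gamma$ is open and contains $A'$. Each $w\notin A'$ has an open neighborhood $O_w$, disjoint from $A'$, on which the constant $\vt(w)$ belongs to $\Gamma$. Glue $\tilde\vt$ and these constants by a locally finite partition of unity subordinate to $\{O\}\cup\{O_w\}$. The result is a control because $\Gamma$ has convex values.
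\end{proof}

For regular controls, we write $\vt_j\to\vt$ if, for every $R$, the function $\sup_{|y|\le R}|\vt_j-\vt|$ of $(t,z)$ tends to $0$ in $\pi$-measure.

\begin{lemma}\label{stab}
If $\vt_j\to\vt$, $P_j\in\cS(\vt_j)$ and $P_j\to P$ weakly, then $P\in\cS(\vt)$. For every regular control $\vt$, the set $\cS(\vt)$ is non-empty, convex and compact.
\end{lemma}

\begin{proof}
Let $\varphi$ be a test function vanishing for $|x|\ge R$. For two regular controls put
$$\mathsf d(\vt,\vt')=\sup_{P'\in\cK}\EE^{P'}\Big[\int_0^T|\cA_\vt\varphi-\cA_{\vt'}\varphi|(t,X_t)dt\Big].$$
The integrand is at most $C\min\{1,\sup_{|y|\le R}|\vt-\vt'|(t,y,Z_t)\}$. Hence $\mathsf d(\vt_j,\vt)\to0$ by \eqref{uac}. By \eqref{uac} and Lemma \ref{lusin}, for each $\e>0$ there is a continuous control $\vt^*$ with $\mathsf d(\vt,\vt^*)\le\e$.

Fix $s<t$ and a continuous function $\Phi$ of the path up to time $s$, with $|\Phi|\le1$. Set
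$$G_\vt=\Phi\cdot\Big(\varphi(t,X_t)-\varphi(s,X_s)-\int_s^t\cA_\vt\varphi(r,X_r)dr\Big).$$
The functional $G_{\vt^*}$ is bounded and continuous, and $\EE^{P_j}[G_{\vt_j}]=0$. Since $P\in\cK$,
$$|\EE^P[G_\vt]|\le\e+\lim_j|\EE^{P_j}[G_{\vt^*}]|\le\e+\limsup_j\mathsf d(\vt^*,\vt_j)\le2\e.$$
Thus $P\in\cS(\vt)$. In particular $\cS(\vt)$ is closed in $\cK$, and it is clearly convex.

For a continuous control, the coefficients of the equation are continuous with linear growth, so a solution exists by Skorokhod's theorem. By Lemma \ref{lusin}, every regular control is a limit of continuous ones. Compactness of $\cK$ and the first assertion give $\cS(\vt)\ne\emptyset$.
\end{proof}

\subsection{Step 5: the fixed point}
Lemma \ref{stab}, applied to $\vt^\circ(\cdot,\cdot,\delta_0)$, shows that $\cK\ne\emptyset$. For $P\in\cK$ with marginals $\mu_t^P$, put $\vt_P(t,x)=\vt^\circ(t,x,\mu^P_t)$. This is a regular control, by \eqref{first} and Assumption \ref{H3}.

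\begin{lemma}\label{cont}
If $P_j\to P$ in $\cK$, then $\vt_{P_j}\to\vt_P$.
\end{lemma}

\begin{proof}
Put $I_j(t)=\int\Psi(\varrho_{P_j}(t,z))\pi_t(dz)$. Fix $L$, and fix $t$ outside the null set where one of the disintegrations of Step 3 fails. We claim that $\mu_t^{P_j}\Rightarrow\mu_t^P$ along any subsequence on which $I_j(t)\le L$.

Along such a subsequence the laws of $Z_t$, together with its law under $P$, are uniformly absolutely continuous with respect to $\pi_t$. Let $f\in\mathcal C$. By \eqref{ui} and truncation we may assume that $f$ is bounded. By the Scorza-Dragoni and Tietze theorems, $f$ agrees with a continuous function having the same bound, except for $z$ in a set of arbitrarily small $\pi_t$-measure. The claim now follows from weak convergence.

Assumption \ref{H3} and compactness of $\{|y|\le R\}$ then give
$$\one_{I_j(t)\le L}\sup_{|y|\le R}|\vt_{P_j}-\vt_P|(t,y,z)\to0$$
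for almost every $t$ and every $z$. By \eqref{dlvp}, the set $\{I_j>L\}$ has Lebesgue measure at most $C/L$. Hence $\sup_j\pi(\{I_j>L\}\times\R^n)\to0$ as $L\to\infty$, which proves convergence in $\pi$-measure.
\end{proof}

The Kakutani-Fan-Glicksberg theorem \cite{Gli} states that a correspondence from a non-empty compact convex subset of a locally convex Hausdorff space to itself has a fixed point if it has closed graph and non-empty convex values. By Lemmas \ref{stab} and \ref{cont}, it applies to $P\mapsto\cS(\vt_P)$ on $\cK$.

A fixed point $P$ solves the martingale problem with drift $B(t,x,\mu^P_t)$ and covariance $\Sigma\Sigma^*(t,x,\mu^P_t)$. It is therefore the law of a weak solution of \eqref{mkv}. The estimates \eqref{moments} follow from \eqref{cond} and Jensen's inequality. \qed

\section{Krylov estimate: proof of Theorem \ref{t2}}\label{s3}

\subsection{Step 1: reduction to a statement about measures}
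For a symmetric Borel matrix function $a$ with $\lambda I\le a\le\lambda^{-1}I$, write $L_a=a^{ij}D_iD_j+D_0$. A pair of finite positive measures $\rho\le\nu$ on $S$ is {\it admissible} if, for some such $a$,
\begin{equation}\label{adm}
 \Big|\int L_a\varphi\,d\rho\Big|\le\int\Big(|\varphi|+\sum_{i=1}^d|D_i\varphi|\Big)d\nu,\qquad\varphi\in C_c^\infty(S).
\end{equation}

\begin{proposition}\label{Lp}
For every compact $K\subset S$ there are $p>1$ and $C$ such that, for every admissible pair, $\rho$ has a density on $K$ and $\|\rho\|_{L^p(K)}\le C\nu(S)$.
\end{proposition}

This implies Theorem \ref{t2} with $q=p/(p-1)$. Indeed, let $\rho(A)=\EE[\int_0^\tau\one_A(\xi_t)dt]$, and let $a(\cdot)$ be the density of $A\mapsto\EE[\int_0^\tau a_t\one_A(\xi_t)dt]$ with respect to $\rho$. It satisfies the same bounds as $a_t$. The martingale property gives \eqref{adm} with $\nu=\operatorname{Law}(\xi_0)+\operatorname{Law}(\xi_\tau)+\lambda^{-1}\rho$, whose mass is $2+\lambda^{-1}\EE[\tau]$.

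The rest of the section proves Proposition \ref{Lp}. By compactness it suffices to work near one point, in coordinates. For a smooth compactly supported $\zeta\ge0$ we have
$$\zeta L_a\varphi=L_a(\zeta\varphi)-\varphi L_a\zeta-2a^{ij}D_i\zeta D_j\varphi.$$
Hence $(\zeta\rho,\,C\one_{\operatorname{supp}\zeta}\,\nu)$ is admissible whenever $(\rho,\nu)$ is.

\subsection{Step 2: lifting}
Give $D_0$ weight $2$ and $D_1,\dots,D_d$ weight $1$. Choose $s\ge2$ such that the commutators of weight at most $s$ span the tangent space at the given point.

Let $G$ be the simply connected group whose Lie algebra is freely generated by $\widehat D_0,\dots,\widehat D_d$, with the same weights, subject only to the vanishing of commutators of weight greater than $s$. Fix a basis of commutators $\widehat D_I$, of weights $w_I$, that contains the generators. We view them as left-invariant fields and use exponential coordinates $v=(v_I)$. Then $v^{-1}=-v$, Lebesgue measure is bi-invariant, and the $\widehat D_I$ are divergence free. Put
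$$\delta_rv=(r^{w_I}v_I),\qquad\|v\|=\max_I|v_I|^{1/w_I},\qquad G_R=\{\|v\|<R\},\qquad Q=\sum_Iw_I\ge3.$$

We use the Rothschild-Stein lifting and approximation theorem \cite{RS}. For the version with drift see \cite[Sect.~3]{BZ} and \cite{BBP}. It provides additional variables $h$ and smooth fields $\widetilde D_i=D_i+\sum_l\gamma_{il}\partial_{h_l}$, on a neighborhood $U$ of the given point in the enlarged space, with the following properties.
\begin{itemize}
\item[a)] The relation $\eta=\exp(\sum_Iv_I\widetilde D_I)\xi$ defines a smooth map $v=\Theta(\xi,\eta)=-\Theta(\eta,\xi)$ on $U\times U$. Each $\Theta(\xi,\cdot)$ is a diffeomorphism onto a neighborhood of $0$ in $G$.
\item[b)] The function $\|\Theta(\xi,\eta)\|$ satisfies the triangle inequality up to a constant factor.
\item[c)] The map $\Theta(\xi,\cdot)$ carries $\widetilde D_i$ to $\widehat D_i+\sum_Ic_{iI}(\xi,v)\partial_{v_I}$. The $c_{iI}$ are smooth, and their Taylor series at $v=0$ contain only monomials of weight greater than $w_I-w_i$.
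\end{itemize}

Admissibility passes to the lifted fields. Let a bar denote integration in $h$, and put $\kappa_i=\sum_l\partial_{h_l}\gamma_{il}$. For compactly supported $\varphi$, integration by parts gives $\overline{\widetilde D_i\varphi}=D_i\bar\varphi-\overline{\kappa_i\varphi}$ for $0\le i\le d$. Consequently
$$\overline{\widetilde D_i\widetilde D_j\varphi}=D_iD_j\bar\varphi-\overline{\widetilde D_i(\kappa_j\varphi)+\kappa_i\kappa_j\varphi+\kappa_i\widetilde D_j\varphi}.$$
So $(\rho\otimes dh,\,C\nu\otimes dh)$ is admissible on a small product neighborhood, and a local $L^p$ bound for $\rho\otimes dh$ gives one for $\rho$.

We therefore drop the tildes. By Step 1 and homogeneity, we assume that $\rho$ and $\nu$ are supported in a fixed compact set $K\subset U$ and that $\nu(U)=1$. Write
$$\BB(\xi,r)=\{\eta:\|\Theta(\xi,\eta)\|<r\},\qquad f^{\xi,r}(\eta)=f\big(\delta_{1/r}\Theta(\xi,\eta)\big).$$
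Below, $\xi$ ranges over a compact neighborhood of $K$ in $U$, and $r\le r_0\le1$. We fix $r_0$ so small that all the balls that occur lie in one compact subset of $U$, and those centered in $K$ lie well inside that neighborhood.

By a), $|\BB(\xi,r)|$ is comparable to $r^Q$. Rescaling c) and taking brackets, we get
\begin{equation}\label{approx}
 r^{w_I}D_I(f^{\xi,r})=\big((\widehat D_I+rR_I^{\xi,r})f\big)^{\xi,r}.
\end{equation}
Here the coefficients of the vector fields $R_I^{\xi,r}$, and each of their derivatives, are bounded on the fixed bounded subsets of $G$ that we use, uniformly in $\xi$ and $r$. By b), there is $A\ge2$ such that
\begin{equation}\label{engulf}
 r'\le r,\quad\BB(\xi,2r)\cap\BB(\xi',2r')\ne\emptyset\quad\Longrightarrow\quad\BB(\xi',2r')\subset\BB(\xi,Ar).
\end{equation}

\subsection{Step 3: decay of the oscillation}
Fix $\chi\in C_c^\infty(G_2)$ with $0\le\chi\le1$ and $\chi=1$ on $G_1$. Fix also $\phi\in C_c^\infty(G_{2A})$, nonnegative, of integral $1$, and positive on the closure of $G_A$. Define
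\begin{align*}
 T_rf(\xi)&=r^{-Q}\int f^{\xi,r}d\rho,\qquad u_r=T_r\phi,\qquad a_r(\xi)=\frac{\int a\chi^{\xi,r}d\rho}{\int\chi^{\xi,r}d\rho},\\
 o_r(\xi)&=\sup\Big\{|T_rf(\xi)|:\ f\in C_c^\infty(G_{2A}),\ \|f\|_{C^3}\le1,\ \int f=0\Big\},\\
 g_r(\xi)&=\sup\Big\{r^{-Q}\Big|\int(a-a_r(\xi))f^{\xi,r}d\rho\Big|:\ f\in C_c^\infty(G_1),\ \|f\|_{C^1}\le1\Big\},\\
 \nu_r(\xi)&=r^{1-Q}\nu(\BB(\xi,2Ar)),
\end{align*}
with $a_r=I$ when the denominator vanishes. Thus $u_r$ is the density of $\rho$ seen at scale $r$. The functions $o_r$ and $g_r$ measure the oscillations of $\rho$ and $a$ in a weak norm, and $\nu_r$ collects lower order errors.

We have $g_r\le Cu_r$, and we set $g_r^2u_r^{p-2}=g_r^2/u_r=0$ where $u_r=0$. From now on $1<p\le1+\frac1{2Q}$, and {\it all constants are independent of $p$}. Since $u_r+o_r+\nu_r\le Cr^{-Q}$, $ru_r\le C\nu_r$ and $\int\nu_rd\xi\le Cr$, we have
\begin{equation}\label{err}
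 \int\big(ru_r^p+u_r^{p-1}\nu_r+\nu_r^p\big)d\xi\le Cr^{1-Q(p-1)}\le Cr^{1/2}.
\end{equation}

\begin{lemma}\label{dec}
Let $\alpha$ be a constant symmetric matrix with $\lambda I\le\alpha\le\lambda^{-1}I$, and let $\widehat L_\alpha=\alpha^{ij}\widehat D_i\widehat D_j+\widehat D_0$. Let $f\in C_c^\infty(G_{2A})$ with $\|f\|_{C^3}\le1$, and put $f_\theta=\theta^{-Q}f\circ\delta_{1/\theta}$. For $0<\theta\le\theta_0$ there are $\psi,f'\in C_c^\infty(G_1)$ such that
$$f_\theta=\widehat L_\alpha\psi+f',\qquad\int f'=\int f,\qquad\|\psi\|_{C^3}\le C_\theta,\qquad\|f'\|_{C^3}\le C\Big(\theta+\Big|\int f\Big|\Big).$$
The constants $\theta_0<1$, $C$ and $C_\theta$ do not depend on $\alpha$ or $f$, and $C$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
The operator $\widehat L_\alpha$ is left invariant and homogeneous of degree $2<Q$. It and its transpose are hypoelliptic by H\"ormander's theorem. By \cite[Theorem 2.1]{Fol}, it has a fundamental solution $\Gamma_\alpha$ that is smooth away from $0$, homogeneous of degree $2-Q$, and locally integrable.

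The bounds on $\Gamma_\alpha$ are uniform in $\alpha$. Indeed, by freeness, the assignment $\widehat D_0\mapsto\widehat D_0$, $\widehat D_j\mapsto(\alpha^{1/2})^{ij}\widehat D_i$ extends to an automorphism $\Phi_\alpha$ of $G$. It is linear in our coordinates and continuous in $\alpha$, and we may take $\Gamma_\alpha=|\det\Phi_\alpha|^{-1}\Gamma_{\mathrm{Id}}\circ\Phi_\alpha^{-1}$.

The function
$$w(v)=\int f_\theta(\bar v)\Gamma_\alpha(\bar v^{-1}v)d\bar v=\int f_\theta(v\bar v^{-1})\Gamma_\alpha(\bar v)d\bar v$$
solves $\widehat L_\alpha w=f_\theta$. The second formula gives $\|w\|_{C^3(G_1)}\le C_\theta$. Take $\zeta\in C_c^\infty(G_1)$ equal to $1$ on $G_{1/2}$, and put $\psi=\zeta w$ and $f'=f_\theta-\widehat L_\alpha\psi$. Then $\int f'=\int f$.

For small $\theta_0$, the support of $f_\theta$ lies in $G_{1/2}$. So $f'$ vanishes on $G_{1/2}$ and equals $-\widehat L_\alpha(\zeta w)$ elsewhere. Moreover, $\bar v^{-1}v$ stays away from $0$ for $v\in G_1\setminus G_{1/2}$ and $\bar v\in G_{2A\theta_0}$. Since $|\bar v|\le C\theta$ on the support of $f_\theta$, the function
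$$w(v)-\Gamma_\alpha(v)\int f=\int f_\theta(\bar v)\big(\Gamma_\alpha(\bar v^{-1}v)-\Gamma_\alpha(v)\big)d\bar v$$
has $C^5$ norm at most $C\theta$ on $G_1\setminus G_{1/2}$. This gives the bound on $f'$.
\end{proof}

The measure $\rho$ need not be doubling, so $u_r$ and $u_{\theta r}$ need not be comparable. We get around this by working with
$$e_r=o_r^2(u_r+o_r)^{p-2},$$
which is taken to be zero when $o_r=0$.

\begin{lemma}\label{decay}
There is $\theta\in(0,1)$, independent of $p$, such that
$$e_{\theta r}\le\tfrac12e_r+C\big(g_r^2u_r^{p-2}+\nu_r^p\big).$$
\end{lemma}

\begin{proof}
Fix $\xi$ and $r$, and let $\alpha=a_r(\xi)$. For $\psi\in C_c^\infty(G_1)$, formula \eqref{approx} gives
$$(\widehat L_\alpha\psi)^{\xi,r}=(\alpha-a)^{ij}(\widehat D_i\widehat D_j\psi)^{\xi,r}+r^2L_a(\psi^{\xi,r})+O\big(r\|\psi\|_{C^2}\big)\one_{\BB(\xi,r)}.$$
Integrate against $r^{-Q}\rho$. We bound the first term by the definition of $g_r$. We bound the second by \eqref{adm}, using $|D_i\psi^{\xi,r}|\le Cr^{-1}\|\psi\|_{C^1}$ for $1\le i\le d$. The result is
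$$|T_r(\widehat L_\alpha\psi)(\xi)|\le C\|\psi\|_{C^3}(g_r+\nu_r)(\xi).$$

Now use $T_{\theta r}f=T_rf_\theta$ and Lemma \ref{dec}. Apply it first to functions $f$ of mean zero. Then apply it to $f=\phi$, after normalization, noting that $f'-\phi$ has mean zero. With constants $C_1,C_\theta\ge1$, where $C_1$ is independent of $\theta$, and with $E=C_\theta(g_r+\nu_r)$, we obtain
$$o_{\theta r}\le\bar o:=C_1\theta o_r+E,\qquad|u_{\theta r}-u_r|\le C_1o_r+E.$$
The second inequality implies
$$u_r+o_r+E\le u_{\theta r}+2C_1o_r+2E\le\frac2\theta(u_{\theta r}+\bar o).$$
The function $o\mapsto o^2(u+o)^{p-2}$ is increasing, and $0<2-p<1$. Therefore
$$e_{\theta r}\le\bar o^2(u_{\theta r}+\bar o)^{p-2}\le\frac4\theta\big(C_1^2\theta^2o_r^2+E^2\big)(u_r+o_r+E)^{p-2}
\le4C_1^2\theta\,e_r+\frac{8C_\theta^2}\theta\big(g_r^2u_r^{p-2}+\nu_r^p\big).$$
In the last step we used $E\ge\nu_r$. Take $\theta=\min\{\theta_0,(8C_1^2)^{-1}\}$.
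\end{proof}

\subsection{Step 4: a square function bound for the coefficient}
Put $H(r)=\int u_r^pd\xi$. The next lemma uses the boundedness of $a$, but not \eqref{adm}.

\begin{lemma}\label{square}
For $0<\e<r_0$,
$$\int_\e^{r_0}\!\!\int g_r^2u_r^{p-2}\,d\xi\,\frac{dr}r\le CH(\e).$$
\end{lemma}

\begin{proof}
Write $\omega=(\xi,r)$, with $\e\le r\le r_0$. Put $d\omega=r^{-Q-1}d\xi\,dr$ and $m(\omega)=\rho(\BB(\xi,Ar))$. Note that $m(\omega)\le Cr^Qu_r(\xi)$. Brackets denote the scalar product of $L^2(\rho)$.

The supremum defining $g_r$ can be restricted to a countable family. So we can choose, measurably in $\omega$, a function $f_\omega$ that achieves at least half of it. Define
$$h_\omega=(f_\omega-c_\omega\chi)^{\xi,r},\qquad c_\omega=\frac{\int f_\omega^{\xi,r}d\rho}{\int\chi^{\xi,r}d\rho}\in[-1,1],$$
with $0/0=0$. Then $|h_\omega|\le2\cdot\one_{\BB(\xi,2r)}$ and $\int h_\omega d\rho=0$. Moreover $\int ah_\omega d\rho=\int(a-a_r(\xi))f_\omega^{\xi,r}d\rho$. Hence
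\begin{equation}\label{gbound}
 \frac{g_r(\xi)^2}{u_r(\xi)}\le Cr^{-Q}\sum_{i,j}\frac{\langle a^{ij},h_\omega\rangle^2}{m(\omega)}.
\end{equation}

\smallskip\noindent{\it Almost orthogonality.}
Let $r'\le r$. By \eqref{approx}, $|D_Ih_\omega|\le Cr^{-w_I}$. Each $\eta\in\BB(\xi',2r')$ equals $\exp(\sum v_ID_I)\xi'$ with $|v_I|\le(2r')^{w_I}$. Integration along this flow gives $|h_\omega(\eta)-h_\omega(\xi')|\le Cr'/r$. Since $h_{\omega'}$ has $\rho$-mean zero,
$$|\langle h_\omega,h_{\omega'}\rangle|\le C\frac{r'}r\rho(\BB(\xi',2r')),$$
and the left side vanishes unless $\BB(\xi,2r)$ meets $\BB(\xi',2r')$.

Fix $\omega$. For $r'\le r$, Fubini's theorem and \eqref{engulf} give
$$(r')^{-Q}\int|\langle h_\omega,h_{\omega'}\rangle|d\xi'\le C\frac{r'}r\int_{\BB(\xi,Ar)}\frac{|\BB(\eta,2r')|}{(r')^Q}\rho(d\eta)\le C\frac{r'}rm(\omega).$$
For $r'>r$ we exchange the roles of $\omega$ and $\omega'$. Only $\xi'\in\BB(\xi,Ar')$ contribute, so the same quantity is at most $C(r/r')m(\omega)$. Integrating against $dr'/r'$, we get
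$$\int|\langle h_\omega,h_{\omega'}\rangle|d\omega'\le Cm(\omega).$$

We now apply Schur's test. For bounded $\kappa$, the inequality $2|\kappa(\omega)\kappa(\omega')|\le\kappa(\omega)^2+\kappa(\omega')^2$ yields
$$\Big\|\int\kappa(\omega)h_\omega\,d\omega\Big\|_{L^2(\rho)}^2\le C\int\kappa^2m\,d\omega.$$
Given a bounded function $b$, take $\kappa(\omega)=\langle b,h_\omega\rangle/m(\omega)$. Then $\int\kappa^2m\,d\omega=\langle b,\int\kappa h_\omega d\omega\rangle$, and the Cauchy-Schwarz inequality gives
\begin{equation}\label{bessel}
 \int\frac{\langle b,h_\omega\rangle^2}{m(\omega)}d\omega\le C\int b^2d\rho.
\end{equation}

\smallskip\noindent{\it Inserting the weight.}
For $t>0$, let $F_t$ be the union of the balls $\BB(\xi,2r)$ with $\e\le r\le r_0$ and $u_r(\xi)>t$. Using \eqref{gbound}, and \eqref{bessel} with $b=a^{ij}\one_{F_t}$, we find
\begin{equation}\label{level}
 \int_\e^{r_0}\!\!\int_{\{u_r>t\}}\frac{g_r^2}{u_r}\,d\xi\,\frac{dr}r\le C\rho(F_t).
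\end{equation}
For $\eta\in K$ we have $\e^{-Q}\int\phi^{\xi,\e}(\eta)d\xi\ge c$. Hence every Borel set $F$ satisfies
\begin{equation}\label{thick}
 \rho(F)\le C\int_{F^\e}u_\e\,d\xi,\qquad F^\e:=\bigcup_{\eta\in F}\BB(\eta,2A\e).
\end{equation}

By b) there is $A'$ such that, for $r\ge\e$, the set $\BB(\xi,2Ar)^\e$ is contained in the ball of radius $A'r$ about any of its points. Define the maximal function
$$\cM u(\zeta)=\sup_{r\le A'r_0}r^{-Q}\int_{\BB(\zeta,r)}|u|.$$
If $u_r(\xi)>t$, then $t\le Cr^{-Q}\rho(\BB(\xi,2Ar))$. So \eqref{thick} shows that $\cM u_\e>ct$ on all of $\BB(\xi,2Ar)^\e$. Thus $(F_t)^\e\subset\{\cM u_\e>ct\}$, and a second use of \eqref{thick} gives
$$\rho(F_t)\le C\int_{\{\cM u_\e>ct\}}u_\e\,d\xi.$$

Multiply \eqref{level} by $(p-1)t^{p-2}$ and integrate over $t>0$. We obtain
$$\int_\e^{r_0}\!\!\int g_r^2u_r^{p-2}\,d\xi\,\frac{dr}r\le C\int(\cM u_\e)^{p-1}u_\e\,d\xi\le C\|\cM u_\e\|_p^{p-1}\|u_\e\|_p.$$
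The operator $\cM$ is bounded on $L^\infty$, and of weak type $(1,1)$ by Vitali's covering lemma. By Marcinkiewicz interpolation its norm on $L^p$ is at most $C/(p-1)$. Since $(C/(p-1))^{p-1}$ is bounded for $1<p\le2$, the lemma follows.
\end{proof}

\subsection{Step 5: growth of the $L^p$ norm}
\begin{lemma}\label{growth}
For $0<r\le r_0$,
$$|rH'(r)|\le C(p-1)\int e_r\,d\xi+Cr^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\check D_I$ be the image of $\widehat D_I$ under $v\mapsto-v$. These fields are divergence free and form a frame on $G$. Since $\Theta(\xi,\eta)=-\Theta(\eta,\xi)$, we can use \eqref{approx} with center $\eta$ to differentiate in $\xi$. This gives
\begin{equation}\label{dxi}
 r^{w_I}D_I(T_rf)=T_r(\check D_If)+O\big(\|f\|_{C^1}\nu_r\big),\qquad f\in C_c^\infty(G_{2A}).
\end{equation}

The generator of the dilations can be written as $\sum_Iw_Iv_I\partial_{v_I}=\sum_I\gamma_I\check D_I$, with smooth functions $\gamma_I$. Its divergence is $Q$, so
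$$r\partial_ru_r=-T_r\Big(Q\phi+\sum_Iw_Iv_I\partial_{v_I}\phi\Big)=-\sum_IT_r\big(\check D_I(\gamma_I\phi)\big).$$
Put $c_I=\int\gamma_I\phi$ and $f_I=(\gamma_I-c_I)\phi$. By \eqref{dxi},
\begin{equation}\label{dr}
 r\partial_ru_r=-\sum_Ir^{w_I}D_I\big(T_rf_I+c_Iu_r\big)+O(\nu_r).
\end{equation}
The functions $f_I$ and $\check D_I\phi$ have mean zero, and $|f_I|\le C\phi$. Therefore
\begin{equation}\label{two}
 |T_rf_I|\le C\min\{u_r,o_r\},\qquad|r^{w_I}D_Iu_r|\le C(o_r+\nu_r).
\end{equation}

Multiply \eqref{dr} by $pu_r^{p-1}$ and integrate by parts; $u_r$ and $T_rf_I$ are smooth with compact support in $U$. The terms with $c_I$ are integrals of $c_Ir^{w_I}D_I(u_r^p)$. These, and all other terms containing $\operatorname{div}D_I$, are $O(r\int u_r^p)$. By \eqref{err} we are left with
$$rH'(r)=p(p-1)\sum_I\int_{\{u_r>0\}}u_r^{p-2}\,(r^{w_I}D_Iu_r)\,T_rf_I\,d\xi+O(r^{1/2}).$$
To justify the integration by parts, replace $u_r^{p-1}$ by $(u_r+\delta)^{p-1}$ and let $\delta\to0$, using $|T_rf_I|\le Cu_r$ for dominated convergence.

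Finally, $u^{p-2}o\min\{u,o\}\le2o^2(u+o)^{p-2}$ for $u>0$ and $o\ge0$, as one checks separately for $o\le u$ and $o>u$. The lemma follows from \eqref{two} and \eqref{err}.
\end{proof}

\subsection{Proof of Proposition \ref{Lp}}
For $\e<\theta r_0$, put $\mathcal E=\int_\e^{r_0}\int e_r\,d\xi\,\frac{dr}r$, which is finite. The scales in $[\theta r_0,r_0]$ contribute at most $C$. For the others we use Lemma \ref{decay}, and then Lemma \ref{square} and \eqref{err}:
$$\mathcal E\le C+\int_{\e/\theta}^{r_0}\!\int e_{\theta r}\,d\xi\,\frac{dr}r\le C+\frac12\mathcal E+CH(\e).$$
So $\mathcal E\le C(1+H(\e))$. Integrating Lemma \ref{growth} and using $H(r_0)\le C$, we get
$$H(\e)\le C+C(p-1)\mathcal E\le C+C_2(p-1)H(\e),$$
where $C_2$ is independent of $p$ and $\e$. Choose $p>1$ with $C_2(p-1)\le\frac12$. Then $\|u_\e\|_p\le C$ for all small $\e$.

For a continuous compactly supported $f\ge0$, it follows that
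$$c\int f\,d\rho\le\liminf_{\e\to0}\int fu_\e\,d\xi\le C\|f\|_{p/(p-1)}.$$
By duality, $\rho$ has a density with $\|\rho\|_p\le C$. This proves Proposition \ref{Lp}, and with it Theorem \ref{t2}. \qed

\section{Non-existence: proof of Theorem \ref{t3}}\label{s4}
Coefficients that read the germ of the path at time zero are a known source of counterexamples for path-dependent equations; the idea goes back to Tsirelson \cite{Tsi}, see also Barlow \cite{Bar}. Here a smooth drift stores enough of that germ in the digits of $X_{0,t}$.

For $j\ge1$ let $t_j=\gamma_j=2^{-j}$ and $I_j=[t_j,(1+\gamma_j^4)t_j]$. These intervals are disjoint. Let $\eta_j\ge0$ be smooth, supported in $I_j$ and of integral $1$, and put $H_j(t)=\int_{-\infty}^t\eta_j$. Let $g_j:\R\to[0,1]$ be smooth, equal to $0$ for $|v|\le\sqrt{t_j}$ and to $1$ for $|v|\ge(1+\gamma_j)\sqrt{t_j}$. Define
$$F(t,v)=\sum_j\e_j\eta_j(t)g_j(v),$$
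where $0<\e_{j+1}\le\e_j/3$ and $\e_j$ is so small that the $j$-th term has $C^j$ norm at most $2^{-j}$. Then $F$ has the required regularity.

The map $(b_j)\mapsto\sum_j\e_jb_j$ is a homeomorphism of $\{0,1\}^{\mathbb N}$ onto a compact subset of $\R$. Put $h(w)=2$ if $w=\sum_j\e_jb_j$ for a binary sequence with $\limsup_j\frac1j\sum_{i\le j}b_i\le\frac12$. Put $h(w)=1$ for all other $w\in\R$. This is a Borel function, and changing finitely many digits does not change its value. Set
$$\sigma(t,x_0,x_1)=\begin{cases}h\big(x_0-\e_jH_j(t)g_j(x_1)\big)&\text{if }t\in I_j,\\ h(x_0)&\text{if }t\notin\bigcup_jI_j.\end{cases}$$

Suppose that $(X,W)$ solves \eqref{counter} on $[0,T]$. We consider only those $j$ with $I_j\subset[0,T]$, and put $b_j=0$ for the others.

We first show that $X_{1,t_j}$ is rarely near the thresholds of $g_j$. The martingale $N_s=X_{1,st_j}/\sqrt{t_j}$, $s\in[0,1]$, satisfies $1\le d\langle N\rangle_s/ds\le4$. For $v_0\in\R$ and $\gamma>0$, let
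$$w(s,v)=r^{-1/8}e^{-\zeta},\qquad r=1-s+\gamma^2,\qquad\zeta=\frac{(v-v_0)^2}{8r}.$$
For $1\le\alpha\le4$,
$$\partial_sw+\frac\alpha2\partial_v^2w=\frac wr\Big(\frac{1-\alpha}8+\Big(\frac\alpha4-1\Big)\zeta\Big)\le0.$$
So $\EE[w(1,N_1)]\le w(0,0)\le1$, which gives $\PP(|N_1-v_0|\le\gamma)\le e^{1/8}\gamma^{1/4}$. This bound with $v_0=\pm1$, and Doob's inequality, yield
$$\PP\Big(\big||X_{1,t_j}|-\sqrt{t_j}\big|\le2\gamma_j\sqrt{t_j}\Big)\le C\gamma_j^{1/4},\qquad
\PP\Big(\sup_{t\in I_j}|X_{1,t}-X_{1,t_j}|>\gamma_j\sqrt{t_j}\Big)\le4\gamma_j^2.$$
By the Borel-Cantelli lemma there is an almost surely finite $j_0$ such that
$$g_j(X_{1,t})=b_j:=\one_{\{|X_{1,t_j}|>\sqrt{t_j}\}}\qquad\text{for all }t\in I_j,\ j\ge j_0.$$

For $0<t<t_{j_0}$ we then have $X_{0,t}=\sum_j\e_jb_jH_j(t)$. Whether or not $t$ lies in some $I_j$, the argument of $h$ in $\sigma(t,X_t)$ is a tail of the series $\sum_j\e_jb_j$. Hence
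$$\sigma(t,X_t)=\varsigma:=h\Big(\sum_j\e_jb_j\Big),\qquad0<t<t_{j_0}.$$
For $i\in\{1,2\}$, on the event $\{\varsigma=i,\ j_0\le j\}$, the continuous martingale $X_{1,t}-iW_t$ has zero quadratic variation on $[0,t_j]$, and so vanishes there. Thus, almost surely, $b_j=\one_{\{\varsigma|W_{t_j}|>\sqrt{t_j}\}}$ for all large $j$.

The sequence $W_{t_j}/\sqrt{t_j}$ is stationary and Gaussian with covariances $2^{-|i-j|/2}$, so it is ergodic. Let $\mathcal N$ be a standard normal variable. On $\{\varsigma=1\}$ the averages of the $b_j$ converge to $\PP(|\mathcal N|>1)<\frac12$, and the definition of $h$ forces $\varsigma=2$. On $\{\varsigma=2\}$ they converge to $\PP(|\mathcal N|>\frac12)>\frac12$, which forces $\varsigma=1$. Both events therefore have probability zero, a contradiction. \qed

\end{document}
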